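\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\C}{{\bf C}}
\newcommand{\R}{{\bf R}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\PP}{{\bf P}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cX}{{\cal X}}
\newcommand{\cY}{{\cal Y}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\q}{{\mathfrak q}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\ach}{\widehat{\rm ch}}
\newcommand{\adeg}{\widehat{\deg}\,}
\newcommand{\tr}{{\rm tr}}
\newcommand{\covol}{{\rm covol}}
\newcommand{\Fr}{{\rm Fr}}
\newcommand{\prf}{\noindent{\bf Proof: }}
\newcommand{\qed}{\hfill$\Box$\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
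\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Holomorphic torsion and Artin $L$-functions\\ at negative integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\newpage

\begin{center}
{\bf Introduction}
\end{center}

The formula of Lerch, Chowla and Selberg gives the height of an elliptic curve with complex multiplication in terms of the logarithmic derivative of a Dirichlet $L$-function at zero. P. Colmez \cite{Col} conjectured an extension to all abelian varieties with complex multiplication, in which Artin $L$-functions appear. V. Maillot and D. R\"ossler \cite{MR1}, \cite{MR2} conjectured that this is the case $n=1$ of a general law. For a family of abelian varieties with endomorphisms, the degree $n$ part of the arithmetic Chern character of the eigenbundles in de Rham cohomology should be given by the numbers $\frac{L'}{L}(\chi,1-n)$.

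For $n\ge2$, cases with Dirichlet characters were obtained from the arithmetic fixed point formula in \cite{MR1}, \cite{MR2} and by K. K\"ohler \cite{Koe}. Further evidence comes from the arithmetic volumes of Shimura varieties \cite{Kue}, \cite{KRY}, \cite{BBK}, \cite{BH}. Over totally real fields such volumes were computed by X. Yuan \cite{Yuan} and Z. Guo \cite{Guo}. As far as we know, only Dirichlet $L$-functions, Dedekind zeta functions and quotients of the latter have been reached in these degrees. In this paper we reach arbitrary Artin characters, in every degree $n\ge2$.

Our starting point is an idea of A. Deitmar \cite{Dei}. He divides the holomorphic torsion of a unitary representation $\varphi$ by the $\dim\varphi$-th power of the $L^2$-torsion. The logarithm of the quotient is a sum over the fundamental group, in which $\varphi$ enters only through its character. We apply this to the symmetric powers of a monodromy representation. Their torsion turns out to be negligible, and so the height in question becomes a growth rate which can be found one prime at a time.

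The results are as follows. Let $K$ be a number field and let $k/\Q$ be a finite Galois extension with group $G$ which contains the conjugates of $K$. Let $\cX$ be a regular integral scheme, projective and flat over $\cO_k$, of dimension $n=d+1\geq 2$, with generic fibre $X$. Let $\cA\to\cX$ be a polarized abelian scheme with an action of $\cO_K$. For an embedding $\tau:K\to k$ put
$$
\cH_\tau=H^1_{dR}(\cA/\cX)\otimes_{\cO_K\otimes\cO_\cX,\,\tau}\cO_\cX .
$$
This is a vector bundle. Its generic fibre carries the Hodge filtration $0\to\omega_\tau\to H_\tau\to t_\tau\to0$. For an irreducible character $\chi$ of $G$ set
$$
\delta(\tau)=\deg_k\ch_d(\omega_\tau),\qquad
c_\chi(\tau)=\frac1{|G|}\sum_{g\in G}\chi(g)\,\delta(g\tau).
$$
On the level of arithmetic degrees, the conjecture of Maillot and R\"ossler predicts
\begin{equation}\label{MR}
\frac{\adeg\ach_n(\omega_\tau\oplus t_\tau)}{[k:\Q]}
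=-\sum_\chi c_\chi(\tau)\frac{L'}{L}(\chi,1-n)-\frac{\delta(\tau)}2\sum_{j=1}^{n-1}\frac1j
\end{equation}
up to logarithms of bad primes.

Call $\tau$ {\bf definite} if $\omega_\tau=0$ or $t_\tau=0$. Then $\delta(\tau)=0$, and the polarization gives $H_\tau$ a flat metric. Our main result, Theorem \ref{main}, is that for every definite $\tau$
$$
\frac{\adeg\ach_n(\cH_\tau)}{[k:\Q]}=-\sum_\chi c_\chi(\tau)\frac{L'}{L}(\chi,1-n).
$$
This is an exact identity of real numbers. No prime is excluded and there is no condition on $G$. Every Artin character with $L(\chi,1-n)\neq0$ occurs in such an identity (Corollary \ref{all}).

Together with the known case of the trivial character, the theorem proves (\ref{MR}) for {\it all} $\tau$ and all even $n$ when $K$ is a CM field, stable under the Rosati involution, with only one indefinite place (Corollary \ref{one}). This covers the unitary Shimura curves over all totally real fields other than $\Q$. It also covers the unitary Shimura varieties which are definite at all places but one, over the same fields, and their subvarieties.

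We do not prove the conjecture in its full generality. We compute arithmetic degrees on projective bases, not classes in the arithmetic Chow group. An indefinite $\tau$ is treated only in Corollary \ref{one}. Our error term is $a^{-d}\log a$ with $a\to\infty$, so we get nothing for $n=1$.

Several other ideas are borrowed. The torsion of symmetric powers was used by C. Soul\'e \cite{Sou1} to prove the arithmetic Bogomolov inequality. Proposition \ref{small} is close in spirit to S. Zhang's theorem on successive minima \cite{Zh}, and its proof uses O. Gabber's bound for torsion in homology \cite{Sou2}. Derivatives of theta functions are a standard tool of the slope method \cite{Bost}. Section \ref{local} is a version for families of Colmez's computation of the valuations of $p$-adic periods \cite{Col}. Its lattices approximate flat models like those of C. Deninger and A. Werner \cite{DW}. For arithmetic volumes over function fields see \cite{FYZ}.

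\bigskip

{\bf Notation}

An {\bf arithmetic variety} is a regular integral scheme, projective and flat over $\Z$. Its dimension is always $n=d+1\ge2$. Script letters denote objects over $\Z$ and the corresponding roman letters denote their generic fibres.

An {\bf alteration} is a surjective generically finite morphism $\cY\to\cX$ of arithmetic varieties. Its degree is written $[\cY:\cX]$, and pullback multiplies arithmetic degrees by this number. By \cite{dJ}, every integral projective scheme which is generically finite and surjective over $\cX$ is dominated by an alteration. We omit pullbacks from the notation.

Metrics are smooth and invariant under complex conjugation. A Hermitian bundle is {\bf flat} if its curvature vanishes. We use the characteristic classes of \cite{GS1} with rational coefficients. The class attached to the $j$-th complete symmetric function is written $\hat s_j$, so that
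\begin{equation}\label{segre}
\sum_{j\ge0}\hat s_j=\exp\Big(\sum_{j\ge1}(j-1)!\,\ach_j\Big).
\end{equation}

We write $\PP(\cE)$ for the bundle of rank one quotients of $\cE$. Sections of $S^m\cE$ are viewed as sections of $\cO(m)$, and their {\bf sup norm} is taken on $\PP(\cE)(\C)$. Artin $L$-functions are formed with the arithmetic Frobenius and without Gamma factors.

\section{Holomorphic torsion}

\subsection{The quotient by the $L^2$-torsion}

Let $Y$ be a compact connected K\"ahler manifold with universal covering $\tilde Y$ and fundamental group $\Gamma$. Call a Hermitian holomorphic line bundle $M$ on $Y$ {\bf admissible} if $M\otimes K_Y^{-1}$ has positive curvature.

A finite dimensional unitary representation $\varphi$ of $\Gamma$ defines a flat bundle $E_\varphi$. Let $\triangle_{q,\varphi}$ be the Laplacian on $(0,q)$-forms with values in $M\otimes E_\varphi$. The {\bf holomorphic torsion} is
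$$
T(\varphi)=\prod_{q\ge1}\det(\triangle_{q,\varphi})^{q(-1)^{q+1}} .
$$
The {\bf $L^2$-torsion} $T^{(2)}$ is formed in the same way from the Laplacians $\tilde\triangle_q$ of $M$ on $\tilde Y$ and the $\Gamma$-trace.

\begin{proposition}\label{torsion}
Let $M$ be admissible. Then $H^q(Y,M\otimes E_\varphi)=0$ for $q\ge1$, and there is a constant $C$, independent of $\varphi$, with
$$
\left|\log\frac{T(\varphi)}{(T^{(2)})^{\dim\varphi}}\right|\le C\dim\varphi .
$$
In particular $\log T(\varphi)=O(\dim\varphi)$.
\end{proposition}

\prf
By the Bochner--Kodaira--Nakano inequality the operators $\triangle_{q,\varphi}$ and $\tilde\triangle_q$ with $q\ge1$ are bounded below by a number $c>0$ which depends only on $Y$ and $M$. This gives the vanishing and shows that $T^{(2)}$ is defined.

We now argue as in \cite[Proposition 4.1]{Dei}. Put
$$
\Theta(t)=\sum_{q\ge1}q(-1)^{q+1}\left(\tr\, e^{-t\triangle_{q,\varphi}}-\dim\varphi\ \tr_\Gamma\, e^{-t\tilde\triangle_q}\right).
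$$
Let $h^q_t$ be the heat kernel of $\tilde\triangle_q$ and let $\cF$ be a fundamental domain. The heat kernel on $Y$ is obtained by summing over $\Gamma$, and the term of the identity is the $\Gamma$-trace. Hence
$$
\Theta(t)=\sum_{\gamma\ne1}\tr\,\varphi(\gamma)\sum_{q\ge1}q(-1)^{q+1}\int_\cF\tr\, h_t^q(x,\gamma x)\,dx .
$$
We have $|\tr\,\varphi(\gamma)|\le\dim\varphi$. The Gaussian bound for $h^q_t$ and the at most exponential volume growth of $\tilde Y$ therefore give $|\Theta(t)|\le C\dim\varphi\, e^{-c'/t}$ for $t\le1$. They also give $\tr\, e^{-\triangle_{q,\varphi}}\le C\dim\varphi$.

The degree $q=0$ has weight zero in $\Theta$. So the spectral gap gives $|\Theta(t)|\le C\dim\varphi\, e^{-ct}$ for $t\ge1$. The logarithm to be estimated equals $-\int_0^\infty\Theta(t)\,dt/t$.
\qed

For locally symmetric spaces the sum over $\gamma$ is evaluated in \cite{Dei} by means of zeta functions. We only need its size, and so $Y$ may be arbitrary.

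\subsection{Symmetric powers}

Let $\cY$ be an arithmetic variety with a K\"ahler metric. For a Hermitian bundle $\cF$ whose higher cohomology groups are finite put
$$
\hat\chi(\cF)=-\log\covol\, H^0(\cY,\cF)+\sum_{q\ge1}(-1)^q\log\#H^q(\cY,\cF),
$$
where the covolume refers to the $L^2$-norm. The arithmetic Riemann--Roch theorem \cite{GS2} says that $\hat\chi(\cF)$, corrected by half the logarithm of the holomorphic torsion, equals $\adeg(\ach(\cF)\,{\rm Td}^A)_n$. Here ${\rm Td}^A$ is a class on $\cY$ with constant term $1$ which does not depend on $\cF$.

\begin{proposition}\label{growth}
Let $\cE$ be a flat Hermitian bundle of rank $r$ on $\cY$, and let $\cM$ be a Hermitian line bundle which is admissible on $\cY(\C)$. Give $S^m\cE$ the quotient metric of $\cE^{\otimes m}$. Then
$$
\hat\chi(S^m\cE\otimes\cM)=\frac{m^{r+d}}{(r+d)!}\,\adeg\hat s_n(\cE)+O(m^{r+d-1}).
$$
\end{proposition}

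\prf
By Proposition \ref{torsion} the higher cohomology is finite and the logarithm of the torsion is $O(m^{r-1})$. It remains to find $\ach(S^m\cE)$.

The classes $\ach(\wedge^i\cE)$ are given by the usual universal polynomials \cite[\S7]{GS1}. The exact Koszul complex $\wedge^\bullet\cE\otimes S^{m-\bullet}\cE$ consists of flat bundles and parallel maps, so its Bott--Chern class is a constant function. The class of a constant function is annihilated by the $\hat c_j(\cE)$ with $j\geq1$, because the Chern forms vanish.

By induction on $m$, the class $\ach(S^m\cE)$ is therefore given by the usual universal polynomial, up to the class of a constant $\kappa_m$. Comparing determinants we get
$$
|\kappa_m|=\sum_{|\alpha|=m}\log(m!/\alpha!)=O(m^r).
$$
The part of degree $j$ of the universal polynomial is
$$
\frac1{j!}\sum_{|\alpha|=m}(\alpha_1x_1+\dots+\alpha_rx_r)^j
=\frac{m^{r-1+j}}{(r-1+j)!}\sum_{|\beta|=j}x^\beta+O(m^{r-2+j}).
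$$
The term $j=n$ gives the leading term of the claim. Since $d\ge1$, all other terms are $O(m^{r+d-1})$.
\qed

\subsection{Bundles of small height}

Fix an arithmetic variety $\cX$, a flat Hermitian bundle $\cH$ of rank $r$ and a very ample Hermitian line bundle $\cL$ on $\cX$. We say that $\cH$ has {\bf small sections} if there is a constant $C$ with the following property. For every integer $a\ge2$ there are $\ell\ge1$ and finitely many elements of
$$
H^0(\cX,S^{a\ell}\cH\otimes\cL^\ell)
$$
of sup norm at most $a^{Ca\ell}$ which have no common zero on the generic fibre $\PP(H)$.

\begin{proposition}\label{small}
Assume that $\cH$ has small sections. Let $a\ge2$, let $\cY\to\cX$ be an alteration and let $\cE$ be a vector bundle on $\cY$ such that
\begin{itemize}
\item[(i)] $\cH\subset\cE\subset\eta^{-1}\cH$, where $\eta\in\cO(\cY)$ is a root of a positive integer,
\item[(ii)] $\cO(a)\otimes\cL$ is nef on all closed fibres of $\PP(\cE)\to{\rm Spec}\,\Z$.
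\end{itemize}
Give $\cE$ the metric of $\cH$. Then
$$
\frac{|\adeg\ach_n(\cE)|}{[\cY:\cX]}\le C\,\frac{\log a+\log|\eta|}{a^{d}},
$$
where $C$ depends only on $\cX$, $\cH$ and $\cL$.
\end{proposition}

\prf
The hypotheses pass to $\cH^{\oplus i}$ and $\cE^{\oplus i}$. By (\ref{segre}) the class $\hat s_n(\cE^{\oplus i})$ is a polynomial in $i$ of degree at most $n$. It has no constant term and its linear coefficient is $(n-1)!\,\ach_n(\cE)$. By interpolation at $i=1,\dots,n$ it suffices to prove the estimate for $\hat s_n$ in place of $\ach_n$. In this proof $C$ denotes constants which depend only on $\cX,\cH,\cL$.

{\bf A resolution.} We use Fujita's vanishing theorem over a noetherian ring \cite[Theorem 1.5]{Kee}. If $\cG$ is a high power of an ample line bundle on a projective scheme, then $\cG\otimes\cN$ has no higher cohomology for any relatively nef line bundle $\cN$. On $\PP(\cE)$ choose such a bundle $\cG=\cO(m_0)\otimes\cM$, with $\cM$ an admissible line bundle on $\cY$. Put
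$$
m=m_0+a\ell s,\qquad \cF=S^m\cE\otimes\cM,\qquad \cN_q=\cO(a\ell)\otimes\cL^{(q+1)\ell}.
$$
Here $\ell$ belongs to $a$ as in the definition of small sections. We let $s\to\infty$ with all other data fixed.

Let $u_0,\dots,u_\nu$ generate $\cL$ on $\cX$. The Koszul complex of the sections $u_i^{\ell s}$ is a right resolution of $\cF$. Its terms are acyclic, because the $\cN_q$ are nef by (ii). So $H^\bullet(\cY,\cF)$ is the cohomology of a complex of lattices
$$
\Lambda^0\stackrel{\partial}{\to}\Lambda^1\stackrel{\partial}{\to}\dots\stackrel{\partial}{\to}\Lambda^\nu,\qquad
\Lambda^q=H^0(\PP(\cE),\cG\otimes\cN_q^{s})^{\oplus\binom{\nu+1}{q+1}} .
$$
The real Chern classes of $E$ vanish. By the Riemann--Roch theorem the ranks of the $\Lambda^q$ are therefore, for large $s$, at most
$$
R=C\,[\cY:\cX]\,m^{r-1}(m/a)^d .
$$

{\bf Norms.} Give the lattices their $L^2$-norms. By Gromov's inequality \cite[Lemma 30]{GS2} these agree with the sup norms up to factors $e^{o(m)}$. Put $b=Cm(\log a+\log|\eta|)$. We claim that for suitable $C$ and large $s$:
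\begin{itemize}
\item[(1)] $\partial$ has norm at most $e^b$, and the isomorphism of $H^0(\cY,\cF)$ with the kernel of $\partial$ in $\Lambda^0$ changes norms by a factor between $e^{-b}$ and $e^b$;
\item[(2)] $\Lambda^q\otimes\Q$ is spanned by elements of $\Lambda^q$ of norm at most $e^b$;
\item[(3)] every nonzero element of $\Lambda^q$ has norm at least $e^{-b}$.
\end{itemize}

Claim (1) holds because $\max_i\|u_i\|$ is bounded above and below on $\cX(\C)$.

For (2), multiply the small sections by the $u_i^{q\ell}$. As $\cH\subset\cE$, we get integral sections of $\cN_q$ of norm at most $a^{Ca\ell}$. They have no common zero on $\PP(E)$, so they define a morphism to a projective space over $\Q$. The direct image of $\cG_\Q$ under this morphism is coherent. Hence $\bigoplus_{s\geq0}H^0(\cG\otimes\cN_q^s)\otimes\Q$ is a finite module over the polynomial ring in these sections. Choose integral generators and multiply them by monomials. This gives (2).

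For (3), fix a Zariski dense set of algebraic points of bounded height on $\PP(H)$ over $X$. One may take the preimages of the points whose coordinates are roots of unity, under a finite surjective map to a projective space. The preimage $\Sigma$ of this set in $\PP(E)$ is dense. On $\Sigma$ the absolute heights satisfy $h_\cL\le C$ and, by (i), $h_{\cO(1)}\le C+\log|\eta|$. Since $L$ is big on $Y$, the height $h_\cM$ is bounded above on $\Sigma$ outside a proper closed subset.

A nonzero integral section $x$ of $\cG\otimes\cN_q^s$ does not vanish at some point $y\in\Sigma$ outside this subset. Therefore
$$
-\log\|x\|_{\sup}\le h_{\cG\otimes\cN_q^s}(y)\le m(C+\log|\eta|)+O(1),
$$
which gives (3).

{\bf Conclusion.} Note that $\log R=o(m)$. By (3) and Minkowski's theorem, every sublattice of $\Lambda^q$ has covolume at least $e^{-2bR}$ in its span. By (1), (2) and Hadamard's inequality, $\Lambda^q$ and $\partial\Lambda^q$ have covolume at most $e^{2bR}$.

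For $q\ge1$ the order of the finite group $H^q(\cY,\cF)$ is the covolume of $\partial\Lambda^{q-1}$ divided by that of its saturation. So it is at most $e^{4bR}$. In degree zero the product $\covol(\ker\partial)\,\covol(\partial\Lambda^0)$ equals $\covol(\Lambda^0)$ times the product of the nonzero singular values of $\partial$. This gives $|\log\covol\,H^0(\cY,\cF)|\le CbR$. Altogether
$$
|\hat\chi(\cF)|\le C\,[\cY:\cX]\,m^{r+d}\,a^{-d}(\log a+\log|\eta|).
$$
Now divide by $m^{r+d}$ and apply Proposition \ref{growth}.
\qed

\section{Theta functions}

\begin{proposition}\label{theta}
Let $\cA$ be a polarized abelian scheme over an arithmetic variety $\cX$. Let $\cH$ be a flat Hermitian bundle whose generic fibre is a quotient of the Hodge bundle $\omega_A$. Then $\cH$ has small sections with respect to every sufficiently ample $\cL$.
\end{proposition}

\prf
By Zarhin's trick $\cB=(\cA\times\cA^\vee)^4$ is principally polarized. Let $g$ be its relative dimension. After clearing denominators there is a map $\omega_\cB\to\cH$ which is surjective on $X$. Take $\cL$ so ample that $\cL\otimes(\det\omega_\cB)^{-1}$ is globally generated.

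It then suffices to find sections of $S^{a\ell}\omega\otimes(\det\omega)^\ell$ on the moduli stack over $\Z$ of principally polarized abelian varieties of dimension $g$, with two properties. They should have no common zero on $\PP(\omega)$ over $\C$. Their norms should be at most $a^{Ca\ell}$ on the compact image of $\cX(\C)$.

Write $e(x)=e^{2\pi ix}$. For $\Omega$ in the Siegel half space, $z\in\C^g$ and $\mu=(\mu',\mu'')\in\R^{2g}$ let
$$
\theta[\mu](z,\Omega)=\sum_{x\in\Z^g+\mu'}e\left(\tfrac12\,{}^tx\Omega x+{}^tx(z+\mu'')\right).
$$
Put $N=4a$ and let $\mu$ run through $\frac1N\Z^{2g}$. We use two classical facts \cite{Ig}, \cite{Mum}.

First, if $\gamma\in{\rm Sp}_{2g}(\Z)$ has lower row $(U,V)$ and $J=U\Omega+V$, then
$$
\theta[\gamma\mu]({}^tJ^{-1}z,\gamma\Omega)=\zeta\,\det(J)^{1/2}\,e\left(\tfrac12\,{}^tzJ^{-1}Uz\right)\theta[\mu](z,\Omega).
$$
Here $\mu\mapsto\gamma\mu$ permutes the characteristics modulo $\Z^{2g}$, and $\zeta^{8N^2}=1$. Changing $\mu$ by an integral vector also multiplies $\theta[\mu]$ by such a root of unity. Second, the functions $\theta[\mu](Nz,\Omega)$ span the sections of the $N^2$-th power of the theta bundle.

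Define $f_{\mu_1,\mu_2}(z,\Omega)$ to be $a!\,N^a(2\pi i)^{-a}$ times the part of degree $a$ in $z$ of
$$
\theta[\mu_1](z,\Omega)\ \theta[\mu_2](iz,\Omega).
$$
In the transformation law of this product the two quadratic exponentials cancel. Hence ${\rm Sp}_{2g}(\Z)$ permutes the $N^{4g}$ functions $f_{\mu_1,\mu_2}^{\,w}$, where $w=8N^2$, considered as forms of weight $S^{aw}\otimes\det^w$.

The Fourier coefficients of $f_{\mu_1,\mu_2}$ are finite sums of terms
$$
e({}^tx_1\mu_1''+{}^tx_2\mu_2'')\,\left(N\,{}^t(x_1+ix_2)z\right)^a .
$$
These are polynomials in $z$ over the algebraic integers. A Galois automorphism multiplies the $\mu_j''$ by an integer prime to $N$ and possibly replaces $i$ by $-i$. The latter amounts to replacing $\mu_2$ by $-\mu_2$. So the Galois group permutes the $f^{\,w}_{\mu_1,\mu_2}$ as well.

The elementary symmetric functions $\sigma_j$ of the $f^{\,w}_{\mu_1,\mu_2}$, for $1\leq j\leq N^{4g}$, are thus Siegel modular forms of level one with Fourier coefficients in $\Z[z]$. By the $q$-expansion principle \cite[V.1]{FC} they are sections of $S^{awj}\omega\otimes(\det\omega)^{wj}$ over $\Z$.

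Next fix $\Omega$ and $z\ne0$. The third power of the theta bundle is very ample, and $N^2\ge3a+3$. So the $N^2$-th power has a section whose restriction to the line $\C z$ vanishes at the origin to the exact order $a$. It also has a section which does not vanish at the origin. By bilinearity, some $f_{\mu_1,\mu_2}(z,\Omega)$ is nonzero. Therefore the $\sigma_j$ have no common zero.

Finally let $\Omega$ stay in a compact set which covers the image of $\cX(\C)$, and take the characteristics in $[0,1]^{2g}$. Cauchy's inequality gives $\|f_{\mu_1,\mu_2}\|\le C^aa!\,N^a\le a^{Ca}$. Hence
$$
\|\sigma_j\|\le N^{4gj}a^{Cawj}\le a^{C'awj}.
$$
Raising the $\sigma_j$ to powers of a common weight we obtain the required sections.
\qed

\section{The Frobenius lattices}\label{local}

From now on $K$, $k$, $G$, $\cX$ and $\cA$ are as in the introduction. Put $r=2\dim(\cA/\cX)/[K:\Q]$. The letters $\tau$ and $\rho$ denote embeddings $K\to k$.

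\subsection{The eigenbundles}

\begin{lemma}\label{basic}
The module $H^1_{dR}(\cA/\cX)$ is locally free of rank $r$ over $\cO_K\otimes\cO_\cX$. For every $\rho$ we have $\deg_k\ch_d(t_\rho)=-\delta(\rho)$. For every complex conjugation $c\in G$ we have $\delta(c\rho)=(-1)^n\delta(\rho)$.
\end{lemma}

\prf
At a geometric point of characteristic $p$ the de Rham cohomology is the reduction of the crystalline cohomology. The latter is torsion free over $\cO_K\otimes W$, a product of discrete valuation rings, so it is projective. In characteristic zero the de Rham cohomology is free of rank $r$, by comparison with Betti cohomology. The first claim now follows from the fibrewise criterion for flatness.

The second claim holds because $H_\rho$ carries the Gauss--Manin connection. For the third, choose an embedding $k\subset\C$ which induces $c$. As a smooth bundle, $\omega_{c\rho}$ is then the complex conjugate of $t_\rho$. So $\delta(c\rho)=(-1)^d\deg_k\ch_d(t_\rho)$.
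\qed

\subsection{Construction of the lattices}

Fix $\tau$ with $\omega_\tau=H_\tau$. Fix a prime $\p$ of $k$ above $p$, with valuation $v$ normalized by $v(p)=1$. Let $\bar\rho:\cO_K\to\cO_k/\p$ be the reduction of $\rho$ and let $\sigma$ be the $p$-th power map of $\cO_k/\p$. Let $e$ be the ramification index of the prime $\ker\bar\tau$ of $K$, and let $\varpi\in\cO_K$ be a uniformizer at this prime. For $j\ge0$ put
$$
\epsilon(j,\rho)=\left\{\begin{array}{ll}
1/(ep^j)&\mbox{if $j\ge1$ and $\bar\rho=\sigma^j\bar\tau$,}\\
v(\tau\varpi-\rho\varpi)&\mbox{if $j=0$, $\bar\rho=\bar\tau$ and $\rho\ne\tau$,}\\
0&\mbox{otherwise.}
\end{array}\right.
$$
Write $\Fr$ for the absolute Frobenius morphism in characteristic $p$.

\begin{proposition}\label{lattice}
For every $J\ge1$ there are an alteration $\cY\to\cX$ and a vector bundle $\cE\supset\cH_\tau$ on $\cY$, equal to $\cH_\tau$ outside the fibre over $\p$, with the following properties.
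\begin{itemize}
\item[(a)] $p^\beta\cE\subset\cH_\tau$, where $\beta=\sum_{j<J}\sum_\rho\epsilon(j,\rho)$.
\item[(b)] On the reduced fibre over $\p$ we have $\Fr^{J*}\cE\cong\cH_\rho$ for some $\rho$.
\item[(c)] If $\cE$ is given the metric of $\cH_\tau$, then
$$
\frac{\adeg\ach_n(\cE)}{[\cY:\cX]}=\adeg\ach_n(\cH_\tau)+[k_\p:\Q_p]\log p\sum_{j<J}\sum_\rho\frac{\epsilon(j,\rho)\,\delta(\rho)}{p^{jd}},
$$
where the arithmetic degree on the right is taken on $\cX$.
\end{itemize}
\end{proposition}

\prf
Number the embeddings $\rho_1,\dots,\rho_f$. The partial sums of the $\omega_{\rho_i}$ define a section over $X$ of a flag scheme of $\omega_\cA$. Replace $\cX$ by an alteration which dominates the closure of this section. Then $\omega_\cA$ has an $\cO_K$-stable filtration whose graded pieces are vector bundles on which $\cO_K$ acts through the $\rho_i$. We again call these bundles $\omega_{\rho_i}$.

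Let $\cX^+$ be the normalization of $\cX$ in an algebraic closure of its function field. For an affine open subset of $\cX$ let $R$ be the $\p$-adic completion of the coordinate ring of its preimage in $\cX^+$. This is a $p$-torsion free perfectoid ring \cite{BIM}.

Let $W=W(R^\flat)$, with its Frobenius automorphism $\phi$ and Fontaine's map $\theta:W\to R$. The kernel of $\theta$ is generated by $\xi=p-[p^\flat]$. Here and below, compatible $p$-power roots of algebraic integers are chosen once and for all in $\cO(\cX^+)$.

We use Dieudonn\'e theory over perfectoid rings \cite{Lau}, \cite[\S4.5]{ALB} in the following form. To $\cA$ is attached a finite projective $W$-module $D$, functorially and compatibly with base change in $R$, such that
$$
D/\xi D\cong H^1_{dR}(\cA_R/R),\qquad \phi^{-1*}D\cong\xi^{-1}{\rm Fil}\,D .
$$
Here ${\rm Fil}\,D\subset D$ is the preimage of $\omega_\cA$. (The module $\phi^{-1*}D$ is the first prismatic cohomology of $\cA_R$.) In particular $D\subset\phi^{-1*}D$, with quotient $\omega_\cA\otimes R$.

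{\bf The divisors.} Put $B=\cO_K\otimes W$, let $\phi$ act on the second factor, and put $\theta_\rho=\rho\otimes\theta:B\to R$. The ring $B$ is the product of the rings
$$
B_\iota=\cO_{K,\q}\otimes_{W(\cO_K/\q),\,\iota}W ,
$$
where $\iota$ runs through the homomorphisms $\cO_K\to\cO_k/\p$ and $\q=\ker\iota$. The map $\phi$ sends $B_\iota$ to $B_{\sigma\iota}$.

Choose a uniformizer $\varpi_\q\in\cO_K$ for each $\q$, equal to $\varpi$ for $\q=\ker\bar\tau$. Let $\xi_\rho\in B$ have the component $\varpi_\q\otimes1-1\otimes[\rho(\varpi_\q)^\flat]$ in $B_{\bar\rho}$ and the component $1$ elsewhere. If $P$ is the Eisenstein polynomial of $\varpi_\q$, then
$$
B/\xi_\rho B=W/P([\rho(\varpi_\q)^\flat])W .
$$
The element $P([\rho(\varpi_\q)^\flat])$ is distinguished and lies in $\ker\theta$, so it generates this kernel. It is a multiple of $\xi_\rho$. Hence $\xi_\rho$ is a nonzerodivisor and generates $\ker\theta_\rho$.

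The element $\theta_\tau(\phi^{-j}\xi_\rho)$ equals $1$ unless $\bar\rho=\sigma^j\bar\tau$. In that case it equals $\tau(\varpi)-\rho(\varpi)^{1/p^j}$. It follows that
\begin{equation}\label{meet}
\theta_\tau(\phi^{-j}\xi_\rho)\,R=p^{\epsilon(j,\rho)}R\qquad\mbox{for }(j,\rho)\ne(0,\tau).
\end{equation}

{\bf The chain.} By Lemma \ref{basic} the module $D/\xi D$ is projective of rank $r$ over $B/\xi B$. Since $B$ and $D$ are $\xi$-adically complete and have no $\xi$-torsion, $D$ is projective of rank $r$ over $B$. The filtration of $\omega_\cA$ gives a chain
$$
D=D_0\subset D_1\subset\dots\subset D_f=\phi^{-1*}D,\qquad D_i/D_{i-1}\cong\omega_{\rho_i}\otimes R .
$$
The quotient $D_i/D_{i-1}$ is projective over $B/\xi_{\rho_i}B$, so it has projective dimension at most one over $B$. By descending induction all $D_i$ are projective.

Apply $\phi^{-j*}$ for $0\le j<J$ and join the chains. This gives a chain from $D$ to $\phi^{-J*}D$ whose steps are indexed by the pairs $(j,\rho)$. Now apply $\theta_\tau^*$. There are two kinds of steps.

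At the step $(0,\tau)$ the quotient has the full rank $r$ over $B/\xi_\tau B$. So $D_{i-1}=\xi_\tau D_i$, and we identify the two modules by multiplication with $\xi_\tau$. This is the place where we use that $\tau$ is definite.

At every other step, (\ref{meet}) shows that the map stays injective. Its cokernel $Q_{j,\rho}=\theta_\tau^*\phi^{-j*}(\omega_\rho\otimes R)$ is finite projective over $R/p^{\epsilon(j,\rho)}R$.

We have obtained an increasing chain of projective $R$-modules from $\cH_\tau\otimes R$ to $\theta_\tau^*\phi^{-J*}D$. The last module is contained in $p^{-\beta}\cH_\tau\otimes R$.

Let $\bar\theta_\rho$ be the composite of $\theta_\rho$ with $R\to\bar R=R/\sqrt{pR}$. If $\bar\rho=\sigma^j\bar\tau$, then $\Fr^j\circ\bar\theta_\tau=\bar\theta_\rho\circ\phi^j$ as ring homomorphisms. For such $\rho$ and $(j,\rho)\neq(0,\tau)$ this gives
\begin{equation}\label{frob}
\Fr^{j*}(Q_{j,\rho}\otimes\bar R)\cong\omega_\rho\otimes\bar R,\qquad
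\Fr^{j*}(\bar\theta_\tau^*\phi^{-j*}D)\cong\cH_\rho\otimes\bar R .
\end{equation}

{\bf Descent.} The members of the chain correspond to submodules of the torsion module $(p^{-\beta}\cH_\tau/\cH_\tau)\otimes R$, which is not affected by the completion. The construction is compatible with restriction to smaller affine sets. So we get a chain of quasicoherent sheaves on $\cX^+$ which starts with $\cH_\tau$ and is constant outside the fibre over $\p$.

Consider a step $\cE'\subset\cE''$ with $\epsilon=\epsilon(j,\rho)>0$. Let $Z$ be the part of the divisor of $p^\epsilon$ which lies over $\p$. Then $\cE''(-Z)$ is the kernel of a surjection from $\cE'$ to a vector bundle on the Cartier divisor $Z$. By induction all members of the chain are vector bundles.

The chain and the isomorphisms (\ref{frob}) are finitely presented data. So they descend to a finite cover of $\cX$, and we pull them back to an alteration $\cY$ which dominates this cover. Let $\cE$ be the last member of the chain. Then (a) holds, and (b) is the second isomorphism in (\ref{frob}) for $j=J$.

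{\bf The Chern character.} For a step as above, $\ach(\cE'')-\ach(\cE')$ is the image of the Chern character with supports of $Q_{j,\rho}$ \cite[Theorem 4.8]{GS1}. The normal bundle of $Z$ is trivial. By the Riemann--Roch theorem for regular embeddings \cite[18.1]{Ful}, the part of degree $n$ is therefore the zero cycle $\ch_d(Q_{j,\rho})\cap[Z]$.

Pullback by $\Fr$ multiplies $\ch_d$ by $p^d$. By (\ref{frob}) the degree of our cycle is thus $p^{-jd}$ times the degree of $\ch_d(\omega_\rho)\cap[Z]$. The cycle $[Z]$ is $\epsilon\,e(\p/p)$ times the fibre of $\cY$ over $\p$. Chern numbers are constant in flat families. So the step contributes
$$
[\cY:\cX]\,[k_\p:\Q_p]\,\epsilon\,p^{-jd}\,\delta(\rho)\log p
$$
to the arithmetic degree. Summing over the steps we get (c).
\qed

\section{The Artin $L$-functions}

\subsection{Euler factors and conductors}

Let $\tau$ be as in the last section. Define a class function on $G$ by
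$$
\Phi(g)=\frac1{|G|}\sum_{h\in G}\delta(hgh^{-1}\tau)=\sum_\chi c_\chi(\tau)\,\overline{\chi(g)} .
$$
Note that $\Phi(1)=\delta(\tau)=0$. We extend $\frac{L'}L(\cdot,s)$ and the exponent $f_p(\cdot)$ of the Artin conductor linearly to class functions.

Let $I$ be the inertia group of $\p$ and let $\Phi(p^j)$ be the mean value of $\Phi$ on the coset $\sigma^jI$. Since $n\ge2$, the series
$$
-\frac{L'}{L}(\Phi,n)=\sum_p\sum_{j\ge1}\frac{\Phi(p^j)\log p}{p^{jn}}
$$
converges absolutely.

\begin{lemma}\label{euler}
Write $\epsilon_\p$ for the function $\epsilon$ attached to $\p$. Then
$$
\sum_{\p|p}\frac{[k_\p:\Q_p]}{[k:\Q]}\sum_\rho\frac{\epsilon_\p(j,\rho)\,\delta(\rho)}{p^{jd}}
=\left\{\begin{array}{ll}\Phi(p^j)\,p^{-jn}&\mbox{if }j\ge1,\\ -f_p(\Phi)&\mbox{if }j=0.\end{array}\right.
$$
\end{lemma}

\prf
The group $I$ acts transitively on the $e$ embeddings with reduction $\sigma^j\bar\tau$. For $j\ge1$ the inner sum is therefore $p^{-jn}$ times the mean value of $\delta(g\tau)$ over $g\in\sigma^jI$.

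For $j=0$ let $\pi$ be a uniformizer of $k_\p$, and put $i(g)=|I|\,v(g\pi-\pi)$ for $1\ne g\in I$. For $\rho\ne\tau$ with $\bar\rho=\bar\tau$ we have Tate's formula
$$
v(\rho\varpi-\tau\varpi)=\frac1{|I|}\sum_{g\in I,\ g\tau=\rho}i(g).
$$
See \cite[IV, Proposition 3]{Ser}, whose proof does not use the normality of the subgroup. As $\delta(\tau)=0$, the inner sum equals $|I|^{-1}\sum_{1\ne g\in I}i(g)\delta(g\tau)$.

In both cases the weighted sum over $\p$ averages over the conjugates under $G$. So it replaces $\delta(g\tau)$ by $\Phi(g)$. Finally, the Artin character of $I$ has the value $-i(g)$ at $g\neq1$, and $\Phi(1)=0$. This gives the claim for $j=0$.
\qed

\subsection{The special value formula}

We can now put the pieces together.

\begin{theorem}\label{main}
Let $n\ge2$ and let $\tau$ be definite. Then for every flat metric on $\cH_\tau$ the number $h(\tau)=\adeg\ach_n(\cH_\tau)/[k:\Q]$ is given by
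$$
h(\tau)=-\sum_\chi c_\chi(\tau)\,\frac{L'}{L}(\chi,1-n).
$$
The sum runs over the irreducible characters with $c_\chi(\tau)\ne0$. For these $L(\chi,1-n)$ is finite and nonzero.
\end{theorem}

\prf
Passing to the dual abelian scheme replaces $\omega_\rho$ by $t_\rho^\vee$, and hence $\delta$ by $(-1)^n\delta$. It replaces $\cH_\tau$ by its dual, twisted by a fractional ideal of $k$. The twist does not change $\adeg\ach_n$, because $\deg_k\ch_d(H_\tau)=0$. So both sides are multiplied by $(-1)^n$, and we may assume $\omega_\tau=H_\tau$.

Choose $\cL$ so ample that Proposition \ref{theta} applies to $\cH_\tau$ and that all $\cH_\rho\otimes\cL$ are globally generated. Let $\cE$ be a lattice as in Proposition \ref{lattice}. By (b), the bundle $\cO(p^J)\otimes\cL$ on the reduced fibre of $\PP(\cE)$ over $\p$ is a quotient of $\cH_\rho\otimes\cL$. So it is nef. Since $\cL$ is nef too, we conclude:
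\begin{equation}\label{nef}
\cO(a)\otimes\cL\ \mbox{ is nef on the fibre over $\p$ whenever }\ 0\le a\le p^J .
\end{equation}

Let $a\geq2$ be larger than all primes ramified in $k$. For $p>a$ use Proposition \ref{lattice} with $J=1$. Then $\beta=0$, so the lattice is $\cH_\tau$ itself. Nefness descends along proper surjective maps. By (\ref{nef}) the bundle $\cO(a)\otimes\cL$ is therefore nef on all fibres of $\PP(\cH_\tau)$ over the primes $p>a$.

For each $\p$ above a prime $p\le a$ use Proposition \ref{lattice} with $J=a$. On a common alteration $\cY$ the resulting lattices differ from $\cH_\tau$ in disjoint fibres. So they glue to a vector bundle $\cE$. By (\ref{nef}) it satisfies condition (ii) of Proposition \ref{small}.

The part $j\ge1$ of $\beta$ is at most $1/(p-1)$. The part $j=0$ does not depend on $a$ and vanishes at the unramified primes. After enlarging $\cY$, condition (i) thus holds with
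$$
\log|\eta|\le C+\sum_{p\le a}\frac{\log p}{p-1}\le C'\log a .
$$
Proposition \ref{small}, Proposition \ref{lattice}(c) and Lemma \ref{euler} now give
$$
h(\tau)-\sum_pf_p(\Phi)\log p+\sum_{p\le a}\ \sum_{1\le j<a}\frac{\Phi(p^j)\log p}{p^{jn}}=O\left(\frac{\log a}{a^d}\right).
$$
Let $a\to\infty$. With $f(\chi)$ denoting the conductor, we get
\begin{equation}\label{atn}
h(\tau)=\sum_\chi c_\chi(\tau)\left(\frac{L'}{L}(\bar\chi,n)+\log f(\chi)\right).
\end{equation}

By Lemma \ref{basic} we have $\Phi(cg)=(-1)^n\Phi(g)$ for every complex conjugation $c$. So only characters with $\chi(c)=(-1)^n\chi(1)$ occur. Their Gamma factor is $\gamma(s)^{\chi(1)}$, where $\gamma(s)$ is $\Gamma_\R(s)$ for even $n$ and $\Gamma_\R(s+1)$ for odd $n$. This function is finite and nonzero at $s=n$ and at $s=1-n$. The functional equation shows that the same holds for $L(\chi,1-n)$, and that
$$
\frac{L'}{L}(\bar\chi,n)+\log f(\chi)=-\frac{L'}{L}(\chi,1-n)-\chi(1)\left(\frac{\gamma'}{\gamma}(n)+\frac{\gamma'}{\gamma}(1-n)\right).
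$$
Insert this into (\ref{atn}). The last term drops out, since $\sum_\chi c_\chi(\tau)\chi(1)=\Phi(1)=0$.
\qed

\subsection{Unitary Shimura varieties}

The existence of an integral model is no restriction. Suppose that $A$ is only given over a projective variety over $k$, and that some $\tau$ is definite. The toric part of a semistable reduction has a $K$-vector space of rational characters. If it were nontrivial, it would contribute to both $\omega_\tau$ and $t_\tau$. Hence the closure of the image of the base in the moduli stack over $\cO_k$ is proper. By Chow's lemma and \cite{dJ}, the family extends to an arithmetic variety after a generically finite base change. The endomorphisms extend because the base is normal.

Let $K$ be a CM field of degree at least $4$. A Hermitian space of dimension $n$ over $K$ which has signature $(1,d)$ at one place and is definite at the others gives such a family over a compact ball quotient. Let $\upsilon,\bar\upsilon$ be the two indefinite embeddings, with $\omega_\upsilon$ of rank one. This line bundle has positive curvature on the ball, so $\delta(\upsilon)>0$.

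\begin{corollary}\label{all}
In this situation let $K$ be Galois over $\Q$, and let $G_0$ be the Galois group of its image in $k$. For each $\tau$ define $g_\tau\in G_0$ by $g_\tau\tau=\upsilon$. Let $\psi$ be a virtual character of $G_0$ with $\psi(1)=0$ and $\psi(cg)=(-1)^n\psi(g)$. Then
$$
\frac{L'}{L}(\psi,1-n)=-\frac1{2\delta(\upsilon)}\sum_{\tau\ne\upsilon,\bar\upsilon}\overline{\psi(g_\tau)}\;h(\tau).
$$
\end{corollary}

\prf
The function $\delta$ is supported on $\upsilon$ and $\bar\upsilon$. So $c_\chi(\tau)=2\delta(\upsilon)\chi(g_\tau)/|G_0|$ for the characters of $G_0$ with $\chi(c)=(-1)^n\chi(1)$, and $c_\chi(\tau)=0$ for all other characters of $G$. Apply Theorem \ref{main} and the orthogonality relations. The two omitted embeddings have $\psi(g_\tau)=0$.
\qed

Every Artin character $\chi$ of $\Q$ with $L(\chi,1-n)\ne0$ factors through such a group $G_0$, and we may assume that $K$ contains $\sqrt{-1}$. The corollary applies to $\psi=\chi-\chi(1)\chi_0$. Here $\chi_0$ is the trivial character if $n$ is even, and the character of $\Q(\sqrt{-1})$ if $n$ is odd.

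It remains to treat the indefinite place. Let $K$ be a CM field on which the Rosati involution induces complex conjugation. Call a prime {\bf bad} if it divides $2$, the discriminant of $K$ or the degree of the polarization. Away from the bad primes $\omega_\cA$ is the direct sum of the $\omega_\rho$, and $t_\rho\cong\omega_{\bar\rho}^\vee$.

Give $\omega_\cA$ the metric $\|\alpha\|^2=\frac1{2\pi}|\langle\alpha,\bar\alpha\rangle|$, where $\langle\,,\rangle$ is the rational alternating form defined by the polarization. Give $t_\rho$ the dual metric. For even $n$, the case of the trivial character \cite[Theorem 3.4]{Koe}, \cite{MR1} states that
\begin{equation}\label{trivial}
\frac{\adeg\ach_n(\omega_\cA\oplus\omega_\cA^\vee)}{[k:\Q]}\equiv-\left(\frac{\zeta'}{\zeta}(1-n)+\frac12\sum_{j=1}^{n-1}\frac1j\right)\deg_k\ch_d(\omega_A)
\end{equation}
modulo the rational span of the logarithms of the bad primes. A general polarization is reduced to a principal one by an alteration and an isogeny whose degree involves only bad primes.

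\begin{corollary}\label{one}
Let $n$ be even, and assume that all embeddings except possibly one pair $\upsilon,\bar\upsilon$ are definite. Then formula {\rm(\ref{MR})} holds for every $\tau$, modulo the rational span of the logarithms of the bad primes.
\end{corollary}

\prf
For definite $\tau$ this is Theorem \ref{main}. The sum $\sum_\tau c_\chi(\tau)$ equals $\deg_k\ch_d(\omega_A)$ for $\chi=1$ and vanishes otherwise. So the sum of the formulas (\ref{MR}) over all $\tau$ is (\ref{trivial}). Since $n$ is even, both sides of (\ref{MR}) take the same value at $\upsilon$ and at $\bar\upsilon$. The two remaining cases follow by subtraction.
\qed

For a Shimura curve we have $n=2$. Let $F$ be the maximal totally real subfield of $K$. For $\tau=\upsilon$ the right hand side of (\ref{MR}) is
$$
-\deg(\omega_\upsilon)\left(\frac1{[F:\Q]}\,\frac{\zeta_F'}{\zeta_F}(-1)+\frac12\right).
$$
This is the value known from the height formula of \cite{Yuan}, which we have not used. When $F$ is Galois over $\Q$, the other embeddings separate the individual Artin factors of $\zeta_F$.

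\end{document}
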